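\documentclass[10pt]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\K}{\mathbb K}
\newcommand{\R}{\mathbb R}
\newcommand{\Id}{{\rm Id}}
\newcommand{\im}{{\rm im}}
\newcommand{\tr}{{\rm tr}}
\newcommand{\Fix}{{\rm Fix}}
\newcommand{\eps}{\epsilon}
\newcommand{\inv}{^{-1}}
\newcommand{\ku}{\mathcal}
\newcommand{\triple}[1]{|\!|\!|#1|\!|\!|}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemme}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{prob}[thm]{Problem}

\title{On subspaces without maximal symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every infinite-dimensional Banach space contains $c_0$, $\ell_1$, $\ell_2$ or a subspace with no equivalent maximal norm. None of the three exceptions can be removed, because every separable space containing $c_0$ or a complemented copy of $\ell_1$ admits a maximal norm. We also prove the conjecture of Ferenczi and Rosendal that the isometry group of a complex hereditarily indecomposable space acts nearly trivially.
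\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Maximal norms and the problem of Wood}
The norm of a Banach space $X$ is {\em maximal}, in the terminology of A. Pe\l czy\'nski and S. Rolewicz, if no equivalent norm has a strictly larger group of surjective linear isometries. This amounts to saying that the isometry group is a maximal bounded subgroup of $GL(X)$. The notion grew out of Mazur's rotation problem, since transitive and almost transitive norms are maximal (see the survey \cite{CFR}).

\begin{prob}[G. Wood \cite{W}]
Does every Banach space admit an equivalent maximal norm?
\end{prob}

V. Ferenczi and C. Rosendal \cite{FR} gave the first counterexamples, a complex super-reflexive space and a real reflexive space. Both are hereditarily indecomposable and have no Schauder basis. For classical spaces, the subsequent negative results concern stronger requirements. S. J. Dilworth and B. Randrianantoanina \cite{DR} showed that no subspace of $\ell_p$, $p\neq2$, has an almost transitive renorming, and that certain bounded subgroups of $GL(\ell_p)$ and of $GL(T^{(2)})$ lie in no maximal one. Here $T^{(2)}$ is the $2$-convexified Tsirelson space. They left open whether $T^{(2)}$, or any non-Hilbertian weak Hilbert space, has a maximal norm at all. Recently, J. Wu \cite{Wu} ruled out almost transitive renormings for non-Hilbertian asymptotically Hilbertian spaces, and for spaces whose operators commute modulo the strictly singular ones.

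We show that counterexamples to Wood's problem occur almost everywhere. Throughout, spaces are real or complex, and spaces and subspaces are closed and infinite-dimensional unless we say otherwise.

\begin{thm}\label{main}
Every Banach space contains $c_0$, $\ell_1$, $\ell_2$ or a subspace with no equivalent maximal norm.
\end{thm}

Thus, for $1<p<\infty$, $p\neq 2$, there are super-reflexive counterexamples inside $\ell_p$, over either field. The exception of $\ell_2$ is obviously needed. The other two are needed as well.

\begin{thm}\label{positive}
Every separable Banach space containing $c_0$ or a complemented copy of $\ell_1$ admits an equivalent maximal norm.
\end{thm}

Subspaces of $c_0$ contain $c_0$, and subspaces of $\ell_1$ contain complemented copies of $\ell_1$ \cite{LT}. So the two theorems combine into an exact statement.

\begin{cor}
The following are equivalent for a Banach space $X$.
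\begin{enumerate}
\item Every subspace of $X$ has a further subspace with no equivalent maximal norm.
\item $X$ contains none of $c_0$, $\ell_1$ and $\ell_2$.
\end{enumerate}
\end{cor}

We also obtain two characterisations of Hilbert space. The second answers the question from \cite{DR} mentioned above.

\begin{thm}\label{hilbert}
\begin{itemize}
\item[(a)] A Banach space $X$ is Hilbertian if and only if every subspace of $\ell_2(X)$ admits an equivalent maximal norm.
\item[(b)] A separable asymptotically Hilbertian space, in particular a separable weak Hilbert space, admits an equivalent maximal norm if and only if it is Hilbertian.
\end{itemize}
\end{thm}

\subsection{The two sides of Gowers' dichotomy}
A space is {\em hereditarily indecomposable}, or HI, if none of its subspaces is the direct sum of two subspaces. W. T. Gowers \cite{G} proved that every Banach space contains an HI subspace or an unconditional basic sequence, and the proof of Theorem \ref{main} divides accordingly.

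A group $G\leqslant GL(X)$ acts {\em nearly trivially} if there is a $G$-invariant decomposition $X=F\oplus Y$ with $F$ finite-dimensional and $G$ acting by scalars on $Y$. In \cite{FR} this was established for bounded groups on complex HI spaces that are separable, reflexive and without a basis, and it was conjectured that these three hypotheses are superfluous. They are.

\begin{thm}\label{HI}
Let $X$ be an HI space and $G\leqslant GL(X)$ a bounded subgroup. Then $G$ is norm precompact and, if $X$ is complex, $G$ acts nearly trivially. In particular, no HI space admits an equivalent maximal norm.
\end{thm}

On the unconditional side, we first observe that a maximal norm on a reflexive space forces finite-dimensional pieces of the space to reappear arbitrarily far out. We then build a subspace in which they do not. The construction descends from that of R. Komorowski and N. Tomczak-Jaegermann \cite{KT} of spaces without local unconditional structure, and from its higher-dimensional version by R. Anisca \cite{A}. The additional ingredient is Lemma \ref{tail}, by which three-dimensional blocks that cannot be split globally can nevertheless be split on every subspace of small dimension.

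Theorem \ref{positive} is proved by studying reflections, in the tradition of \cite{KW,SZ}. Its closest predecessor is the theorem of N. J. Kalton and G. Wood \cite{KW} that complex $C_0(S)$ has a maximal norm when $S$ has an infinite dense set of isolated points.

\section{Notation and almost periodic vectors}

\subsection{Notation and earlier results}
The scalar field is $\K$. Let $GL_f(X)$ and $GL_s(X)$ be the groups of automorphisms that differ from $\Id$ by a finite-rank, respectively strictly singular, operator. For $G\leqslant GL(X)$, we write $\Fix(G)$ for the space of fixed vectors and $F_G$ for the linear span of $\bigcup_{g\in G}\im(g-\Id)$. A bounded group consists of isometries for some equivalent norm. On a finite-dimensional invariant subspace, it preserves an inner product and so acts completely reducibly.

We use the following results of \cite{FR}, numbered as in the arXiv version of June 2011. In each of them, $G\leqslant GL(X)$ is bounded.

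\begin{itemize}
\item[(F1)] (Lemmas 3.7, 3.8) If $G\leqslant GL_f(X)$ and $\dim F_G<\infty$, then $X=F_G\oplus\Fix(G)$. This is the case when $G\leqslant GL_f(X)$ is finitely generated.
\item[(F2)] (Proposition 6.3, Theorem 6.4 and its proof) Suppose that $X$ contains no unconditional basic sequence. If $G\leqslant GL_s(X)$, then $G\leqslant GL_f(X)$. If $X$ is complex, an isometry of $X$ has only finitely many eigenvalues. If $X$ is real, its complexification contains no unconditional basic sequence.
\item[(F3)] (Proposition 3.2) If all $G$-orbits are relatively compact, then the strong closure of $G$ is a compact group and the finite-dimensional invariant subspaces span a dense subspace of $X$.
\item[(F4)] (Theorem 4.10, a form of the Jacobs--de Leeuw--Glicksberg decomposition) If $X$ is separable and reflexive, there is an invariant decomposition $X=K_G\oplus N_G$. Here $K_G$ consists of the vectors with relatively compact orbit, and $N_G$ of those whose orbit has $0$ in its weak closure.
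\end{itemize}

\subsection{Consequences of maximality}
The next lemma extends \cite[Proposition 7.5]{FR}.

\begin{lemme}\label{enlarge}
Let $G\leqslant GL(X)$ be bounded and let $X=K\oplus N$ be an invariant decomposition, where possibly $N=\{0\}$. If $K$ is infinite-dimensional and all orbits in $K$ are relatively compact, then $G$ is not a maximal bounded subgroup.
\end{lemme}

\begin{proof}
By (F3), there are finite-dimensional invariant subspaces $\{0\}\neq F'\subsetneq F\subseteq K$. Averaging a projection of $K$ onto $F$ over the strong closure of $G|_K$, we find an invariant complement $Y$ of $F$ in $X$. Let $U$ be the isometry group of a $G$-invariant inner product on $F$. Then $U\times G|_Y$ is bounded, contains $G$ and does not preserve $F'$.
\end{proof}

\begin{prop}\label{escape}
Let $X$ be separable and reflexive, and let $G\leqslant GL(X)$ be a maximal bounded subgroup. Then $N_G$ has finite codimension. Moreover, for every finite-dimensional $E\subseteq N_G$ and every finite-rank operator $R$ on $X$,
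$$\inf_{g\in G}\|Rg|_E\|=0.$$
\end{prop}

\begin{proof}
The first assertion follows from (F4) and Lemma \ref{enlarge}. Let $x_1,\ldots,x_d$ be a basis of $E$. The diagonal action of $G$ on $(N_G)^d$ has no non-zero relatively compact orbit. So, by (F4), there is a net $(g_\alpha)$ in $G$ such that $g_\alpha x_i\to0$ weakly for all $i$.
\end{proof}

Recall that $X$ is {\em asymptotically Hilbertian} if there is a $C$ such that, for every $d$, all $d$-dimensional subspaces of some finite-codimensional $Y_d\subseteq X$ are $C$-isomorphic to $\ell_2^d$. Such spaces are reflexive, and they include the weak Hilbert spaces (results of W. B. Johnson, see \cite[Chapter 14]{P}).

\begin{proof}[Proof of Theorem \ref{hilbert}(b)]
Euclidean norms are maximal. Conversely, give $X$ a maximal norm with isometry group $G$, and let $E\subseteq N_G$ have dimension $d$. Apply Proposition \ref{escape} to a projection $R$ with kernel $Y_d$. For suitable $g\in G$, the map $(\Id-R)g$ is a $2$-isomorphic embedding of $E$ into $Y_d$. So the finite-dimensional subspaces of $N_G$ are uniformly Euclidean. Hence $N_G$ is Hilbertian, and so is $X$.
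\end{proof}

\begin{cor}\label{factor}
Suppose that a reflexive space $Y$ with a finite-dimensional decomposition $(E_n)$ admits an equivalent maximal norm. Then there is a $K$ such that, for all large $n$, there are $m>n$ and operators
$$A\colon E_n\to E_{n+1}\oplus\cdots\oplus E_m,\qquad B\colon E_{n+1}\oplus\cdots\oplus E_m\to E_n$$
with $BA=\Id$ and $\|A\|\,\|B\|\leqslant K$.
\end{cor}

\begin{proof}
Let $G$ be a maximal bounded subgroup, let $P$ be the projection onto $K_G$ along $N_G$, and let $P_n$ be the projection onto $E_n$. As $P$ has finite rank, $\|P_nP\|<1/4$ for large $n$. Fix such an $n$. By Proposition \ref{escape}, we may choose $g\in G$ and then $m$ so that
$$A=(P_{n+1}+\cdots+P_m)\,g(\Id-P)|_{E_n}$$
is as close as we wish to $g(\Id-P)|_{E_n}$. In particular, we can arrange that $P_ng\inv A$ is within $1/2$ of the identity of $E_n$. Take $B=(P_ng\inv A)\inv P_ng\inv$.
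\end{proof}

\section{Bounded groups on hereditarily indecomposable spaces}

\subsection{Finite-rank perturbations of the identity}

\begin{lemme}\label{criterion}
Let $g_j$ be isometries and $x_j$ unit vectors of a complex space such that
$$g_jx_j=\lambda_jx_j,\qquad|\lambda_j-1|\geqslant1,\qquad\|g_ix_j-x_j\|\leqslant4^{-\max(i,j)}\quad(i\neq j).$$
Then $(x_j)$ is an unconditional basic sequence.
\end{lemme}

\begin{proof}
Let $x=\sum a_jx_j$ be a finite sum and $m=\max|a_j|$. For a finite set $S$, put $g_S=\prod_{i\in S}g_i$. The vector $g_Sx_j$ is within $\sum_{i\neq j}\|g_ix_j-x_j\|$ of $\lambda_jx_j$ if $j\in S$, and of $x_j$ otherwise. These errors add up to less than $1/4$. Comparing $g_Sx$ with $x$, we get
$$\Big\|\sum_{j\in S}(\lambda_j-1)a_jx_j\Big\|\leqslant2\|x\|+m/4.$$
Taking $S$ to be a singleton gives $m\leqslant3\|x\|$, so the right-hand side is at most $3\|x\|$. By convexity, $\|\sum\theta_j(\lambda_j-1)a_jx_j\|\leqslant12\|x\|$ whenever $|\theta_j|\leqslant1$. Now take $\theta_j=\pm(\lambda_j-1)\inv$.
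\end{proof}

\begin{thm}\label{finitary}
If $X$ contains no unconditional basic sequence, then every bounded subgroup $G\leqslant GL_f(X)$ acts nearly trivially.
\end{thm}

\begin{proof}
By (F1), it suffices to show that $\dim F_G<\infty$. By (F2), we may assume that $X$ is complex, and we may also assume that $G$ consists of isometries. Note that a non-trivial isometry of a finite-dimensional complex space has a power with an eigenvalue $\lambda$ satisfying $|\lambda-1|\geqslant1$. Let $V$ be the sum of all finite-dimensional irreducible subspaces on which $G$ acts non-trivially.

{\em Step 1: $V$ is finite-dimensional.} Otherwise, there is an infinite linearly independent family $\ku W$ of such subspaces. Each element of $G$ is the identity on all but finitely many of them. Suppose that $g_i\in G$ and unit vectors $x_i\in V$ have been chosen for $i<j$. Pick a finite $S\subseteq G$ such that every $g\in G$ agrees with some $s\in S$, to within $4^{-j}$, on each of these $x_i$. Pick $W\in\ku W$ on which $S$ and $g_1,\ldots,g_{j-1}$ act trivially. Finally, pick $g\in G$ with a unit eigenvector $x_j\in W$ whose eigenvalue satisfies $|\lambda_j-1|\geqslant1$, and put $g_j=s\inv g$ for the corresponding $s$. The resulting sequences contradict Lemma \ref{criterion}.

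It remains to show that $G$ acts trivially on $X/V$. This space contains no unconditional basic sequence. By complete reducibility, its finite-dimensional invariant subspaces consist of fixed vectors. So we may assume that $V=\{0\}$, and we must prove that $G=\{\Id\}$.

{\em Step 2: an inner product.} Let $\ku A$ be the linear span of $\{g-\Id: g\in G\}$, which is an algebra of finite-rank operators. For finitely generated $H\leqslant G$, let $Q_H$ be the projection onto $F_H$ along $\Fix(H)$. It is the average of $\Id-h$ over the compact closure of $H$, and hence lies in the span of $\{h-\Id:h\in H\}$. For any $H$-invariant inner product on $F_H$, the adjoint of $h-\Id$ is $h\inv-\Id$. It follows that $(g-\Id)^*=g\inv-\Id$ extends to a conjugate-linear involution of $\ku A$, that $Q_H^*=Q_H$, and that $|T|=\tr(T^*T)^{1/2}$ is a norm on $\ku A$.

{\em Step 3: if $H_0\leqslant G$ is finitely generated and $Q=Q_{H_0}$, then}
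\begin{equation}\label{mixing}
\inf_{u\in G}\big(\|QuQ\|+\|Qu\inv Q\|\big)=0.
\end{equation}
Let $d$ be the rank of $Q$ and fix an integer $N$. For finitely generated $H\geqslant H_0$, let $U_H$ be the sum of the $H$-irreducible subspaces of dimension at most $N$ on which $Q$ does not vanish. It is a direct sum of some of them, each invariant under $Q$, so $\dim U_H\leqslant Nd$. If $H\leqslant H'$, then $QU_{H'}\subseteq QU_H$, as one sees by splitting $H'$-irreducible subspaces into $H$-irreducible ones.

Suppose that $QU_H\neq\{0\}$ for all $H$. Then these subspaces of $F_{H_0}$ have a common vector $x\neq0$. Each orbit $Hx$ spans a space of dimension at most $Nd$, and hence so does $Gx$. Thus $x$ is fixed, which contradicts $Qx=x$.

So $U_H=\{0\}$ for some $H$. Split $F_H$ into $H$-irreducible subspaces $W_i$ of dimension $n_i$, and let $r_i$ be the rank of $Q$ on $W_i$. Then $\sum r_i=d$, and $n_i>N$ whenever $r_i>0$. By Schur's lemma, the average of $u\inv Qu$ over the closure of $H$ is the scalar $r_i/n_i$ on $W_i$. Therefore the average of $|QuQ|^2=\tr(Qu\inv Qu)$ equals $\sum r_i^2/n_i\leqslant d^2/N$. Now $N$ is arbitrary, $|Qu\inv Q|=|QuQ|$, and all norms on the finite-dimensional space $Q\ku AQ$ are equivalent. This proves (\ref{mixing}).

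{\em Step 4.} If $G\neq\{\Id\}$, some $h\in G$ has a unit eigenvector $x$ whose eigenvalue satisfies $|\lambda-1|\geqslant1$. Choose $u_j$ inductively by applying (\ref{mixing}) to $H_0=\langle h,u_1,\ldots,u_{j-1}\rangle$, and put $g_j=u_jhu_j\inv$ and $x_j=u_jx$. For $i<j$ we have $g_i\in H_0$ and $x,x_i\in F_{H_0}$, whence
$$\|g_ix_j-x_j\|=\|(g_i-\Id)Qu_jQx\|,\qquad\|g_jx_i-x_i\|=\|(h-\Id)Qu_j\inv Qx_i\|.$$
Both can be made smaller than $4^{-j}$, again contradicting Lemma \ref{criterion}.
\end{proof}

\subsection{Complex and real spaces}

\begin{proof}[Proof of Theorem \ref{HI}]
The last assertion follows from precompactness and Lemma \ref{enlarge}. Note that $X$ contains no unconditional basic sequence.

If $X$ is complex, each $g\in G$ is a strictly singular perturbation of a scalar $\lambda_g$ \cite{GM}, and $g\mapsto\lambda_g$ is a bounded homomorphism. So $\{\lambda_g\inv g:g\in G\}$ is a bounded subgroup of $GL_s(X)$. By (F2) and Theorem \ref{finitary}, it acts nearly trivially. Hence so does $G$, which is therefore norm precompact.

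Now let $X$ be real. We may assume that $G$ is norm closed. By \cite{F}, the algebra of operators on $X$ modulo the strictly singular ones is $\R$, $\mathbb C$ or the quaternions. So the quotient map $q$ sends $G$ into the group $S^3$ of unit quaternions. The kernel $N=G\cap GL_s(X)$ acts nearly trivially by (F2) and Theorem \ref{finitary}, and so it is precompact. We need two observations.

(i) {\em Let $g\in G$ and $t_g=2\,{\rm Re}\,q(g)$. Then $S_g=g+g\inv-t_g\Id$ has finite rank and $X=\ker S_g\oplus\im\,S_g$.} Indeed, $S_g$ is strictly singular. After complexifying, each non-zero point of its spectrum is therefore an eigenvalue of finite multiplicity, and the eigenspace contains an eigenvector of $g$. By (F2), the spectrum of $S_g$ is finite, and so is that of $g$, by the spectral mapping theorem. Gelfand's theorem states that an operator with spectrum $\{1\}$ and bounded positive and negative powers is the identity. Applied on the spectral subspaces, it shows that $g$, and hence $S_g$, is diagonalisable. This gives (i).

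(ii) {\em For $a,b\in G$, the linear span $\ku B$ of $\langle a,b\rangle$ is finite-dimensional.} Let $M={\rm span}(\Id,a,b,ab)$. By (i) applied to $a$, $b$ and $ab$, the operators $a\inv$, $b\inv$, $a^2$, $b^2$ and $ba$ belong to $M$ modulo finite rank. So there is a finite-dimensional space $\ku R\subseteq\ku B$ of finite-rank operators such that left and right multiplication by $a^{\pm1}$ and $b^{\pm1}$ map $M$ into $M+\ku R$. By induction on the length of words, $\ku B=M+\ku R\ku B=M+\ku B\ku R$. Hence $\ku B=M+\ku RM+\ku R\ku B\ku R$, which is finite-dimensional.

A proper closed subgroup of $S^3$ has exponent dividing $120$ or has an abelian subgroup of index at most $2$. In particular, it satisfies the law $[x^{120},y^{120}]=1$, which fails in $S^3$. So, if $q(G)$ is dense in $S^3$, there are $a,b\in G$ whose images generate a dense subgroup. By (ii), the closure $H$ of $\langle a,b\rangle$ is compact. Thus $q(H)=S^3$, and $G=NH$ is precompact. If $q(G)$ is finite, $G$ is clearly precompact.

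In the remaining case, after passing to a subgroup of index at most $2$, we may assume that $q(G)$ is abelian and contains a non-real element $q(g)$. The decomposition $X=F_N\oplus\Fix(N)$ is $G$-invariant, and $G$ acts on $\Fix(N)$ as an abelian group. So, by (i), the subspace $Y=\Fix(N)\cap\ker S_g$ is invariant and has a finite-dimensional invariant complement. On $Y$, the operator $J=(4-t_g^2)^{-1/2}(g-g\inv)$ commutes with $G$ and satisfies $J^2=-\Id$. It makes $Y$ a complex HI space on which $G$ acts linearly, and the complex case applies.
\end{proof}

\section{Subspaces of spaces with an unconditional basis}

\subsection{Rows and partitions}
Fix $1\leqslant p\leqslant\infty$. In a space with a $1$-unconditional basis, a {\em row} of length $N$ is a family $u_1,\ldots,u_N$ of finitely and disjointly supported vectors such that
$$\|\lambda\|_p\leqslant\Big\|\sum\lambda_su_s\Big\|\leqslant2\|\lambda\|_p\qquad(\lambda\in\K^N).$$
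Its {\em average} is the vector $N^{-1/p}\sum u_s$.

\begin{defi}
The space has property $(H_p)$, respectively $(L_p)$, if for all $K$ and $n$ and every sequence $(N_i)$ of positive integers, there are an $m$ and disjointly supported rows $R_1,\ldots,R_m$, supported after $n$, such that the following holds.
\begin{itemize}
\item[$(H_p)$] Each $R_i$ has length $N_i$ and, for every choice of $u_i\in R_i$, there is a $t\in\K^m$ with $\|\sum t_iu_i\|>K\|t\|_p$.
\item[$(L_p)$] Each $R_i$ has length at least $N_i$, and the averages $y_i$ of the rows satisfy $\|\sum t_iy_i\|<\|t\|_p/K$ for some $t\in\K^m$.
\end{itemize}
\end{defi}

Note that $(L_p)$ forces $p<\infty$. The core of Theorem \ref{main} is the following statement.

\begin{prop}\label{core}
Let $X_1,\ldots,X_5$ be reflexive spaces with $1$-unconditional bases, all having $(H_p)$ or all having $(L_p)$. Then $X_1\oplus\cdots\oplus X_5$ has a subspace with no equivalent maximal norm.
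\end{prop}

We fix such spaces and give their sum the maximum norm. An {\em $r$-system} consists of a non-empty finite set $I$ and, for each $1\leqslant l\leqslant r$, a family $(a^l_k)_{k\in I}$ of non-zero, finitely and disjointly supported vectors of $X_l$. It defines norms on $\K^I$ by
$$\rho_0(\alpha)=\|\alpha\|_p,\qquad\rho_l(\alpha)=\Big\|\sum_k\alpha_ka_k^l\Big\|\quad(1\leqslant l\leqslant r).$$
Let $I=I_0\cup\cdots\cup I_r$ be a partition, possibly with empty parts. An {\em $\eta$-test of colour $l$} is a non-zero $\alpha$, supported in $I_l$, such that $\rho_{l'}(\alpha)\leqslant\eta\rho_l(\alpha)$ for all $l'\neq l$.

\begin{lemme}\label{ramsey}
For all $0<\eta<1$ and $n$, there is a $3$-system, supported after $n$, for which every partition admits an $\eta$-test.
\end{lemme}

\begin{proof}
In each of the two cases we prove a statement by induction on $r\leqslant3$, for all $\eta$ and $n$. For $r=0$, we take $I$ to be a singleton. To pass from $r$ to $r+1$, we first choose an infinite sequence of $r$-systems on disjoint sets $I^i$, with successive supports after $n$, satisfying the statement for $\eta_i=\eta^22^{-i-r-2}$. The new system has $I=I^1\cup\cdots\cup I^m$ for a suitable $m$. It retains the vectors $a^l_k$, $l\leqslant r$, so only the $a^{r+1}_k$ have to be defined.

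{\em Case $(H_p)$. There is an $r$-system with $\|a^l_k\|\leqslant\eta$ for all $l$ and $k$, such that every partition with $I_0=\emptyset$ admits an $\eta$-test.} This suffices, since a unit coordinate vector supported in $I_0$ is an $\eta$-test of colour $0$.

Apply $(H_p)$ in $X_{r+1}$ with $N_i=|I^i|$ and $K=2/\eta^2$, and let $(a^{r+1}_k)_{k\in I^i}$ be the row $R_i$ multiplied by $\eta/2$. Then $\rho_{r+1}\leqslant\eta\rho_0$ on each $\K^{I^i}$. Consider a partition with $I_0=\emptyset$. If some $I^i$ is disjoint from $I_{r+1}$, the inductive hypothesis gives an $\eta_i$-test in $I^i$ of colour between $1$ and $r$, and this is an $\eta$-test for the new system. Otherwise, choose $k_i\in I^i\cap I_{r+1}$ for every $i$. Let $\alpha$ have coordinates $t_i$ at the points $k_i$, where $t$ is given by $(H_p)$. Then $\rho_{r+1}(\alpha)\geqslant\|t\|_p/\eta$, while $\rho_0(\alpha)=\|t\|_p$ and $\rho_l(\alpha)\leqslant\sum\eta_i|t_i|\leqslant\|t\|_p$ for $1\leqslant l\leqslant r$. So $\alpha$ is an $\eta$-test of colour $r+1$.

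{\em Case $(L_p)$. There are an $r$-system and a strictly positive $c\in\R^I$, with $\|c\|_p=1$ and $\rho_l(c)\leqslant\eta$ for $1\leqslant l\leqslant r$, such that every partition with $\|c1_{I_0}\|_p<2^{-r}$ admits an $\eta$-test of non-zero colour.} This suffices, since for any other partition $c1_{I_0}$ is a $2^r\eta$-test of colour $0$.

Let $c^i$ be the vector associated with $I^i$. By $(L_p)$, there are rows $R_i$ in $X_{r+1}$, whose lengths $M_i$ satisfy $(c^i_k)^pM_i\geqslant1$ for all $k\in I^i$, and a vector $t$ with $\|t\|_p=1$ and $\|\sum t_iy_i\|<\eta^2/2$. By unconditionality and a small perturbation, we may take all $t_i>0$. For $k\in I^i$, choose disjoint sets $B_k\subseteq R_i$ with $|B_k|=\lfloor(c_k^i)^pM_i\rfloor$, and put
$$a^{r+1}_k=\eta\inv|B_k|^{-1/p}\sum_{u\in B_k}u,\qquad c=\sum_it_ic^i.$$
Then $\rho_0\leqslant\eta\rho_{r+1}\leqslant2\rho_0$ on each $\K^{I^i}$. Since $c_k^i|B_k|^{-1/p}\leqslant2M_i^{-1/p}$, we have $\rho_{r+1}(c)\leqslant2\eta\inv\|\sum t_iy_i\|\leqslant\eta$. Also, $\rho_l(c)\leqslant\sum\eta_i\leqslant\eta$ for $1\leqslant l\leqslant r$.

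Consider a partition with $\|c1_{I_0}\|_p<2^{-r-1}$. Then $\|c^i1_{I_0}\|_p<2^{-r-1}$ for some $i$. Let $\alpha=c^i1_{I_{r+1}}$. If $\|\alpha\|_p\geqslant2^{-r-1}$, then
$$\rho_l(\alpha)\leqslant\eta_i\leqslant\rho_0(\alpha)\leqslant\eta\rho_{r+1}(\alpha)\qquad(1\leqslant l\leqslant r),$$
so $\alpha$ is an $\eta$-test. Otherwise, $\|c^i1_{I_0\cup I_{r+1}}\|_p<2^{-r}$. Merging the colours $0$ and $r+1$, we obtain from the inductive hypothesis an $\eta_i$-test $\alpha'$ in $I^i$ of some colour $1\leqslant l\leqslant r$. As $\rho_{r+1}(\alpha')\leqslant2\eta\inv\eta_i\rho_l(\alpha')\leqslant\eta\rho_l(\alpha')$, it is an $\eta$-test for the new system.
\end{proof}

\subsection{Three-dimensional blocks}
For $\xi\in\K^3$, let
$$f_l(\xi)=\xi_l\quad(l=1,2,3),\qquad f_4(\xi)=\xi_1-\xi_2,\qquad f_5(\xi)=\xi_2-\xi_3.$$
Given $0<\eps,\eta<1$, take a $3$-system as in Lemma \ref{ramsey}. Let $(a_k^4)_{k\in I}$ be a row in $X_4$, and let $(a^5_k)_{k\in I}$ be a row in $X_5$ multiplied by $\eps$. We denote by $E(\eps,\eta)$ the space of all $v=(v_k)_{k\in I}$, $v_k\in\K^3$, with the norm
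\begin{equation}\label{norm}
\|v\|=\max_{1\leqslant s\leqslant5}\Big\|\sum_kf_s(v_k)a^s_k\Big\|.
\end{equation}
It is isometric to a finite-dimensional subspace of $X_1\oplus\cdots\oplus X_5$, which may be taken to be supported arbitrarily far out. Its decomposition into three-dimensional blocks is $1$-unconditional.

The next lemma says that these blocks cannot be split. The passage to diagonal blocks in its proof is in the spirit of the criterion of T. Ketonen and A. Borzyszkowski used in \cite{KT,A}.

\begin{lemme}\label{rigid}
There is an absolute constant $\gamma>0$ with the following property. Suppose that the identity of $E=E(\eps,\eta)$ is a finite sum $\sum_\nu T_\nu$ of operators of rank at most $2$, and that $\|\sum\theta_\nu T_\nu\|\leqslant K$ whenever $|\theta_\nu|\leqslant1$. Then $K\geqslant\gamma\eps/\eta$.
\end{lemme}

\begin{proof}
Let $D_{\nu k}$ be the $k$th diagonal $3\times3$ block of $T_\nu$. It is singular, and $\sum_\nu D_{\nu k}=\Id$. We first show that, for an absolute constant $C_1$ and all $v\in E$ and $\phi=(\phi_k)\in E^*$,
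\begin{equation}\label{diag}
\sum_{\nu,k}|\phi_k(D_{\nu k}v_k)|\leqslant C_1K\|\phi\|\,\|v\|.
\end{equation}
Regard $v_j$ and $\phi_k$ as elements of $E$ and $E^*$. The matrix $M^\nu=(\phi_k(T_\nu v_j))_{k,j}$ has rank at most $2$, so its trace class norm is at most $\sqrt2$ times its Hilbert--Schmidt norm. By Khintchine's inequality, applied twice with independent random signs $\sigma_k,\sigma_j'$,
$$\sum_k|M^\nu_{kk}|\leqslant\sqrt2\,\|M^\nu\|_{HS}\leqslant C_1\,\mathbb E\Big|\Big(\sum_k\sigma_k\phi_k\Big)\Big(T_\nu\sum_j\sigma'_jv_j\Big)\Big|.$$
For fixed signs, the sum over $\nu$ of the last absolute values is at most $K\|\phi\|\,\|v\|$. This proves (\ref{diag}).

Let $e_1,e_2,e_3$ be the standard basis of $\K^3$ and $e=e_1+e_2+e_3$. For a $3\times3$ matrix $D$, put
$$\delta_0(D)=|f_4(De)|+|f_5(De)|,\qquad\delta_l(D)=\sum_{j\neq l}|f_l(De_j)|\quad(l=1,2,3).$$
The seminorm $\sum_{l=0}^3\delta_l$ vanishes only on scalar matrices. By compactness and homogeneity, it dominates a fixed multiple of $|\tr D|$ on the closed cone of singular matrices. Since $\sum_\nu\tr D_{\nu k}=3$, there are an absolute constant $c>0$ and a partition $I=I_0\cup\cdots\cup I_3$ such that
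$$\sum_\nu\delta_l(D_{\nu k})\geqslant c\qquad(k\in I_l).$$
Let $\alpha$ be an $\eta$-test, of colour $l$ say, with $\rho_l(\alpha)=1$. Let $\beta$ have norm one in the dual of $(\K^I,\rho_l)$ and satisfy $\sum\alpha_k\beta_k=1$. Then
$$c\leqslant\sum_{\nu,k}|\alpha_k\beta_k|\,\delta_l(D_{\nu k}).$$
If $l\geqslant1$, apply (\ref{diag}) to $\phi=(\beta_kf_l)$, which has norm at most $1$, and to the two vectors $v=(\alpha_ke_j)$, $j\neq l$, which have norm at most $2\eta$. This gives $c\leqslant4C_1K\eta$. If $l=0$, apply (\ref{diag}) to $v=(\alpha_ke)$, which has norm at most $\eta$, and to the functionals $(\beta_kf_4)$ and $(\beta_kf_5)$, which have norm at most $1/\eps$. This gives $c\leqslant2C_1K\eta/\eps$.
\end{proof}

Now choose inductively spaces $E_n=E(\eps_n,\eta_n)$, with successive supports and disjoint index sets $J_n$, so that
$$\sqrt{\eps_n}\leqslant2^{-n}/\dim E_j\quad(j<n),\qquad\eta_n=\eps_n/n.$$
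Let $Y$ be their closed linear span. It is reflexive, $(E_n)$ is a finite-dimensional decomposition of $Y$, and the norm of $Y$ is given by (\ref{norm}), with $k$ ranging over $\bigcup J_n$.

\begin{lemme}\label{tail}
Let $F\subseteq E_{n+1}\oplus\cdots\oplus E_m$ be a subspace of dimension $d\leqslant\dim E_n$. Then there are rank-one projections $\pi_k$ of $\K^3$ such that $\|(\pi_kv_k)_k\|\leqslant3\|v\|$ for all $v\in F$.
\end{lemme}

\begin{proof}
Let $v^1,\ldots,v^d$ be an Auerbach basis of $F$ and put $h^s_k=\sum_i|f_s(v^i_k)|$. Then $\|\sum_kh_k^sa_k^s\|\leqslant d$, and $|f_s(v_k)|\leqslant h_k^s$ for every $v$ in the unit ball of $F$. For $k\in J_j$, define
$$\pi_k\xi=\begin{cases}(0,\xi_2-\xi_1,0)&\text{if }h_k^4\leqslant\sqrt{\eps_j}\,h_k^2,\\(0,0,\xi_3)&\text{otherwise.}\end{cases}$$
Let $v\in F$ with $\|v\|\leqslant1$, and let $w_k=\pi_kv_k$. In both cases, $|f_s(w_k)|\leqslant|f_s(v_k)|$ for $s=1,3,4$, and
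$$|f_2(w_k)|\leqslant\sqrt{\eps_j}\,h_k^2,\qquad|f_5(w_k)|\leqslant|f_5(v_k)|+h_k^4/\sqrt{\eps_j}.$$
Indeed, in the first case $|f_2(w_k)|=|f_5(w_k)|=|f_4(v_k)|\leqslant h^4_k$. In the second, $f_2(w_k)=0$ and $|f_5(w_k)|\leqslant|f_5(v_k)|+h^2_k$. Moreover,
$$\Big\|\sum_{k\in J_j}h_k^4a_k^5\Big\|\leqslant2\eps_j\Big\|\sum_{k\in J_j}h_k^4a_k^4\Big\|\leqslant2\eps_jd.$$
By unconditionality and the triangle inequality, $\|w\|\leqslant1+2d\sum_{j>n}\sqrt{\eps_j}\leqslant3$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Suppose that $Y$ admits a maximal norm, and let $K$, $A$ and $B$ be given by Corollary \ref{factor} for a large $n$. Apply Lemma \ref{tail} to $F=A(E_n)$. Regard $\pi_k$ and $\pi_k'=\Id_{\K^3}-\pi_k$ as operators on $Y$ that vanish on all blocks but the $k$th. The operators $B\pi_kA$ and $B\pi_k'A$ have rank at most $2$, and they add up to the identity of $E_n$. As the block decomposition is $1$-unconditional, they satisfy the hypothesis of Lemma \ref{rigid} with constant $7K$. So $7K\geqslant\gamma n$ for all large $n$, which is absurd.
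\end{proof}

\subsection{Locating the construction}

\begin{lemme}\label{dichotomy}
Let $X$ have a $1$-unconditional basis. Suppose that there are rows of every length supported arbitrarily far out, but that $X$ does not contain $\ell_p$ (or $c_0$, if $p=\infty$). Then five disjoint subsets of the basis span spaces that all have $(H_p)$ or all have $(L_p)$.
\end{lemme}

\begin{proof}
Suppose first that some sequence of successive rows, with lengths tending to infinity, has averages $y_i$ satisfying $\|\sum t_iy_i\|\leqslant C\|t\|_p$ for a constant $C$. By hypothesis, no subsequence of $(y_i)$ satisfies a reverse inequality. Divide the rows into five infinite families. Their supports span five spaces with $(L_p)$.

If there is no such sequence, divide in the same way an arbitrary sequence of successive rows with lengths tending to infinity. Let $K$, $n$ and $(N_i)$ be given. In any one of the five resulting spaces, take successive rows of lengths $iN_i$, supported after $n$. Cut the $i$th of them into $N_i$ rows of length $i$. The averages of these form a row $R_i$ of length $N_i$. By assumption, for every $(u_i)\in\prod_iR_i$ there is a finitely supported $t$ with $\|\sum t_iu_i\|>K\|t\|_p$. By compactness of $\prod_iR_i$, the supports of these $t$ can be taken inside a fixed interval $[1,m]$. This is $(H_p)$.
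\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that $X$ contains none of $c_0$, $\ell_1$ and $\ell_2$. By Gowers' dichotomy and Theorem \ref{HI}, we may assume that $X$ has an unconditional basis, and by renorming that this basis is $1$-unconditional. By James' theorem \cite{LT}, $X$ is reflexive. By Krivine's theorem \cite{Kr}, there is a $p$ for which the basis has rows of every length arbitrarily far out. (In the complex case, apply the theorem to the real span of the basis.)

If $X$ does not contain $\ell_p$, Lemma \ref{dichotomy} and Proposition \ref{core} conclude the proof. Otherwise, $1<p<\infty$ and $p\neq2$. Then, by Dvoretzky's theorem, $X$ contains $(\sum_n\ell_2^n)_{\ell_p}$. This reflexive space has rows for the exponent $2$ and does not contain $\ell_2$, so the same two results apply to it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}(a)]
Only one implication needs proof, so let $X$ be non-Hilbertian. Let $g_i$ and $g_{i,s}$ be independent standard $\K$-valued Gaussian variables. By Kwapie\'n's theorem \cite{Kw}, $X$ fails to have Gaussian type $2$ or Gaussian cotype $2$. In the first case, there are for every $j$ unit vectors $x_1,\ldots,x_m$ and a $t$ with
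$$\Big\|\sum t_ig_ix_i\Big\|_{L_2(X)}>j\|t\|_2.$$
In the second case, this norm can instead be made less than $\|t\|_2/j$.

Let $V_{j,N}\subseteq L_2(X)$ be spanned by the $1$-unconditional family $(g_{i,s}x_i)_{i\leqslant m,\,s\leqslant N}$. For fixed $i$, any of these vectors form a row for the exponent $2$. Selecting for each $i$ one vector, or one average, gives a sequence isometric to $(g_ix_i)$. So the reflexive space $V=(\sum_{j,N}V_{j,N})_{\ell_2}$ has $(H_2)$ or $(L_2)$. Finite-dimensional subspaces of $L_2(X)$ embed almost isometrically into $\ell_2(X)$, so $V^5$ embeds into $\ell_2(X)$. Proposition \ref{core} now applies.
\end{proof}

\section{Maximality in spaces containing $c_0$ or $\ell_1$}

\subsection{Reflections}
A {\em reflection} is an operator $r=\Id-\phi(\cdot)v$ with $\phi(v)=2$, and $v$ is called a {\em root} of $r$. Reflections lying in a common bounded group have two elementary properties.
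\begin{itemize}
\item[(R1)] Two of them with proportional roots are equal, since their product is unipotent.
\item[(R2)] Finitely many of them, $r_i=\Id-\phi_i(\cdot)v_i$, preserve the span of their roots and some inner product $(\cdot|\cdot)$ on it. On this span, $\phi_i(w)=2(w|v_i)/(v_i|v_i)$.
\end{itemize}
Let $\Omega$ be a countably infinite set, and write $\langle x,y\rangle=\sum x_a\overline{y_a}$. For $0\neq\nu\in\ell_1(\Omega)$, let
$$s_\nu x=x-2\frac{\langle x,\nu\rangle}{\langle\nu,\nu\rangle}\nu.$$
We call $\nu$ {\em simple} if its support is a single point, or two points at which $\nu$ has the same modulus. An injection $\iota\colon\Omega\to\Omega$ acts on $\ell_1(\Omega)$ by $\iota e_a=e_{\iota(a)}$. Note that $\iota\nu$ is a norm limit of images of $\nu$ under finitary permutations.

\begin{lemme}\label{simple}
If an equivalent norm $N$ on $\ell_1(\Omega)$ is invariant under $s_\nu$ and under all finitary permutations, then $\nu$ is simple.
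\end{lemme}

\begin{proof}
By conjugating and taking limits, $N$ is invariant under every $s_{\iota\nu}$. Fix $a$ in the support of $\nu$ and put $\lambda=\|s_\nu e_a\|_1$. Given $x=\sum_{k\leqslant n}x_ke_{b_k}$ with distinct $b_k$, choose injections $\iota_k$ with disjoint ranges such that $\iota_k(a)=b_k$. The product of the $s_{\iota_k\nu}$ maps $x$ to a vector of $\ell_1$-norm $\lambda\|x\|_1$. So $M=\sup\|x\|_1/N(x)$ satisfies $\lambda M\leqslant M$, that is, $\lambda\leqslant1$. Since $s_\nu e_a$ has $\ell_2$-norm one, it is supported on a single point. This means that $\nu$ is simple.
\end{proof}

\subsection{Spaces containing $c_0$}

\begin{proof}[Proof of Theorem \ref{positive}, first part]
By Sobczyk's theorem, $X\cong c_0\oplus Z$. Embed $Z$ into $\ell_\infty$ by a norming sequence of functionals, each repeated infinitely often. This shows that we may assume $c_0\subseteq X\subseteq\ell_\infty$. We claim that the supremum norm is maximal on $X$. Its isometry group contains the set $\ku R$ of all $s_\nu$ with $\nu$ simple. Let $G$ be a bounded group containing the isometry group.

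Let $r=\Id-\phi(\cdot)v$ be a reflection in $G$. Apply (R2) to $r$ together with the sign changes $s_{e_a}$ and the transpositions of a finite set of coordinates. As $(e_a|e_a)$ does not depend on $a$ in this set, we get $\phi(e_a)=\kappa\overline{v_a}$ there, for some $\kappa>0$. Since $v\neq0$, a single $\kappa$ works for all $a$. Hence $v\in\ell_1$ and $r=s_v$ on $c_0$. By Lemma \ref{simple}, applied to the dual action on $\ell_1$, the vector $v$ is simple. So $r\in\ku R$ by (R1).

Thus every $u\in G$ permutes $\ku R$ by conjugation. The sign changes are exactly those $r\in\ku R$ for which no product $rr'$, $r'\in\ku R$, has order $3$. So $u$ permutes the sign changes, and there are a permutation $\sigma$ and scalars $\lambda_a$ with $(ux)_{\sigma(a)}=\lambda_ax_a$ for all $x\in X$. Each $u(e_a-e_b)$ is simple, so $|\lambda_a|$ is constant. This constant is $1$ because $G$ is bounded. Hence $u$ is an isometry.
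\end{proof}

\subsection{Spaces containing a complemented copy of $\ell_1$}

\begin{proof}[Proof of Theorem \ref{positive}, second part]
Write $X\cong Z\oplus\ell_1$ with $Z$ infinite-dimensional. Take a linearly independent total sequence in $Z^*$. Let $(z_n^*)$ consist of one unit vector from each line spanned by a non-zero rational combination of its terms. The $z_n^*$ are pairwise non-proportional. Since the plane spanned by any two of them contains infinitely many others, we have the following.
\begin{itemize}
\item[(i)] Every cofinite subset of $\{z_n^*\}$ is total.
\item[(ii)] If $h$ is an operator on $Z$ and all but finitely many $z_n^*$ are eigenvectors of $h^*$, then $h$ is scalar.
\end{itemize}
Let $\Omega$ be the disjoint union of countably infinite sets $\Omega_n$, which we call {\em classes}, and let $w_n=2^{-n^2}$. Let $Y$ be the space of all $y\in\ell_1(\Omega)$ for which there is a vector $z(y)\in Z$, necessarily unique, such that
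$$\sum_{a\in\Omega_n}y_a=w_nz_n^*(z(y))\qquad\text{for all }n.$$
We give $Y$ the norm $\|y\|_1+\|z(y)\|$. The map $y\mapsto z(y)$ has a bounded linear right inverse, and its kernel $V$ is isomorphic to $\ell_1$. So $Y\cong X$.

Let $G_0$ be the group of unimodular multiples of those permutations of $\Omega$ that preserve each class. It consists of isometries of $Y$. It contains the transpositions $t_{ab}$, for $a\neq b$ in a common class, which are reflections with roots $e_a-e_b$. It suffices to show that every bounded group $G\geqslant G_0$ equals $G_0$. Let $\triple\cdot$ be an equivalent $G$-invariant norm.

Let $r=\Id-\phi(\cdot)v$ be a reflection in $G$, and let $\Omega_n$ be a class on which $\nu=v|_{\Omega_n}$ is non-zero, hence non-constant. Apply (R2) to $r$ and the transpositions of finite subsets of $\Omega_n$. We obtain a $\kappa>0$ such that $\phi(e_a-e_b)=\kappa\overline{(\nu_a-\nu_b)}$ for all $a,b\in\Omega_n$. Hence
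$$\phi(y)=\kappa\langle y|_{\Omega_n},\nu\rangle+\psi(y),$$
where $\psi$ vanishes on the vectors of $\ell_1(\Omega_n)$ with sum zero. Put $\theta=\psi(v)=2-\kappa\langle\nu,\nu\rangle$.

{\em Step 1: $\nu$ is simple.} Fix injections $\iota_0,\iota_1,\ldots$ of $\Omega_n$ into itself with disjoint ranges, and put
$$v^k=v-\nu+\iota_k\nu,\qquad\phi^k(y)=\kappa\langle y|_{\Omega_n},\iota_k\nu\rangle+\psi(y),\qquad r_k=\Id-\phi^k(\cdot)v^k.$$
Then $\psi(v^k)=\theta$. Each $r_k$ is a norm limit of conjugates of $r$ by finitary permutations of $\Omega_n$, and so preserves $\triple\cdot$. For $x\in\ell_1(\Omega_n)$, let
$$x^{[m]}=\sum_{k=1}^{2m}(-1)^k\iota_kx\in V,\qquad N(x)=\limsup_m\triple{x^{[m]}}/m.$$
This is an equivalent norm on $\ell_1(\Omega_n)$, invariant under finitary permutations.

Put $c=2\langle x,\nu\rangle/\langle\nu,\nu\rangle$, $y^0=x^{[m]}-\frac c2v^0$ and $y^k=r_ky^{k-1}$ for $1\leqslant k\leqslant2m$. We claim that
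$$y^k=y^{k-1}-(-1)^kc\,v^k,\qquad\psi(y^k)=(-1)^{k+1}c\theta/2.$$
The second formula holds for $k=0$. Both follow by induction, since
$$\phi^k(y^{k-1})=(-1)^k\big(\kappa\langle x,\nu\rangle+c\theta/2\big)=(-1)^kc.$$
Therefore $y^{2m}=(s_\nu x)^{[m]}-\frac c2v^0$. As $\triple{y^{2m}}=\triple{y^0}$ for every $m$, we get $N(s_\nu x)=N(x)$. So $\nu$ is simple by Lemma \ref{simple}.

{\em Step 2: $r$ is a transposition.} Let $a,b\in\Omega_n$ with $\nu_a\neq0=\nu_b$. The vector
$$r(e_a-e_b)=e_a-e_b-\kappa\overline{\nu_a}\,v$$
is a root of $rt_{ab}r\in G$. So its restriction to $\Omega_n$ is simple, by Step 1. Its coordinate at $b$ is $-1$, and its coordinate at $a$ is $1-\kappa|\nu_a|^2$. Hence $\kappa|\nu_a|^2\in\{1,2\}$, and $\kappa|\nu_a|^2=1$ if $\nu$ is supported on two points. In particular,
$$1\leqslant|\phi(e_a-e_b)|\,|\nu_a|\leqslant2\|\phi\|\,|\nu_a|.$$
This bound holds in every class, so $v$ has finite support. By (i), $z(v)=0$. Thus each non-zero restriction $\nu$ of $v$ to a class has sum zero. It is therefore supported on two points and satisfies $\phi(\nu)=\kappa\langle\nu,\nu\rangle=2$. As $\phi(v)=2$, there is only one such class. So $v$ is a multiple of some $e_a-e_b$, and $r=t_{ab}$ by (R1).

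{\em Step 3: $G=G_0$.} By Step 2, any $u\in G$ permutes the transpositions by conjugation. The infinite maximal families of pairwise non-commuting transpositions are exactly the families $\{t_{ab}\}_b$, $a\in\Omega$. So there is a permutation $\sigma$ of $\Omega$, mapping each $\Omega_n$ onto some $\Omega_{\tau(n)}$, such that $ut_{ab}u\inv=t_{\sigma(a)\sigma(b)}$. Then $u(e_a-e_b)$ is a multiple of $e_{\sigma(a)}-e_{\sigma(b)}$. By linearity, the factor $\lambda_n$ depends only on the class $\Omega_n$ of $a$ and $b$, and $\|u\inv\|\inv\leqslant|\lambda_n|\leqslant\|u\|$. The conjugation relation now gives
$$(uy)_{\sigma(a)}-(uy)_{\sigma(b)}=\lambda_n(y_a-y_b)\qquad(y\in Y).$$
Letting $b$ tend to infinity in $\Omega_n$, we get $(uy)_{\sigma(a)}=\lambda_ny_a$.

Thus $uV=V$, and the induced automorphism $h$ of $Z\cong Y/V$ satisfies
$$w_{\tau(n)}\,h^*z^*_{\tau(n)}=\lambda_nw_nz^*_n.$$
So $w_{\tau(n)}/w_n$ is bounded above and away from zero, which forces $\tau(n)=n$ for large $n$. By (ii), $h=\lambda\Id$ for some $\lambda$. As the $z_n^*$ are pairwise non-proportional, $\tau(n)=n$ and $\lambda_n=\lambda$ for all $n$. Finally, $|\lambda|=1$ because $G$ is bounded. So $u\in G_0$.
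\end{proof}

\section{Questions and concluding comments}

By Theorem \ref{positive}, the existence of a maximal norm on every subspace does not characterise Hilbert space among all Banach spaces. For reflexive spaces, we have not been able to decide the corresponding question.

\begin{prob}
Suppose that $X$ is reflexive and that every subspace of $X$ admits an equivalent maximal norm. Is $X$ Hilbertian?
\end{prob}

By Theorem \ref{main}, every subspace of such an $X$ contains $\ell_2$. By Theorem \ref{hilbert}, the answer is positive if $\ell_2(X)$ embeds into $X$, or if $X$ is separable and asymptotically Hilbertian.

Dilworth and Randrianantoanina \cite[Problem 1.1]{DR} asked the analogous question for almost transitive norms, without assuming reflexivity. Almost transitive norms are maximal, and neither $c_0$ nor $\ell_1$ admits one \cite{DR}. So Theorem \ref{main} shows that, if every subspace of $X$ has an almost transitive renorming, then every subspace of $X$ contains $\ell_2$. This was obtained in \cite{DR} for stable spaces.

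\end{document}
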